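\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newtheorem{problem}{Problem}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\ch}{\mathfrak C}
\newcommand{\fN}{\mathfrak N}
\newcommand{\fT}{\mathfrak T}
\newcommand{\fW}{\mathfrak W}
\newcommand{\sP}{\mathsf P}
\newcommand{\sQ}{\mathsf Q}
\newcommand{\sR}{\mathsf R}
\newcommand{\sU}{\mathsf U}
\newcommand{\E}{\mathbb E}
\newcommand{\hf}{\widehat f}
\newcommand{\pu}[1]{|#1|_\omega^\circ}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}

\begin{document}
\title[Two weight testing on arbitrary shapes]{A two weight theorem for $\alpha$-fractional singular integrals with testing on balls, on arbitrary shapes, or on one arbitrary function}
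\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\sigma$ and $\omega$ be arbitrary locally finite positive Borel measures on $\R^n$, and let $T^\alpha$ be an $\alpha$-fractional singular integral whose kernel has smoothness of order greater than $n-\alpha$. Assume only the classical $A_2^\alpha$ condition, with the diagonal removed. We show that $T^\alpha$ is bounded from $L^2(\sigma)$ to $L^2(\omega)$ if and only if $T^\alpha$ and its dual satisfy the testing conditions on indicators of balls. Balls can be replaced by any family of sets of bounded eccentricity occurring at all positions and scales. Indicators can be replaced by the translates and dilates of any one nonzero bounded function that is $O(|y|^{-\theta})$ for some $\theta>n-\alpha$.

These statements follow from one cancellation condition, in which $|B|_\sigma$ is enlarged to $\sup_{t\ge1}t^{-2(n-\alpha)}|tB|_\sigma$. The exponent $2(n-\alpha)$ is sharp. No energy, doubling or weak boundedness condition is assumed. For the vector of Riesz transforms, the two testing conditions on balls alone characterize boundedness.
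\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the choice of test functions for the two weight inequality
\begin{equation}\label{norm}
\|T^\alpha(f\sigma)\|_{L^2(\omega)}\le\fN\,\|f\|_{L^2(\sigma)},
\end{equation}
where $T^\alpha$ is an $\alpha$-fractional singular integral on $\R^n$ and $0\le\alpha<n$. Sawyer, Shen and Uriarte-Tuero \cite[Theorem 1]{SaShUr} derived \eqref{norm} from testing on \emph{quasicubes}, the images of cubes under a fixed biLipschitz map. They also assumed two one-tailed $\mathcal A_2^\alpha$ conditions, two energy conditions, a weak boundedness property and the absence of common point masses. We show that when the kernel has more than $n-\alpha$ derivatives, the shape of the test sets plays no role, and that a tailless $A_2^\alpha$ condition can replace all the other assumptions. The test sets we allow are the following.

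\begin{definition}\label{shapes}
A collection $\mathcal E$ of bounded Borel sets is a \emph{family of shapes} if there is $\lambda\ge1$ such that for every ball $B$ some $E\in\mathcal E$ satisfies $B\subset E\subset\lambda B$.
\end{definition}

\begin{example}
Balls, cubes and quasicubes each form a family of shapes. So do the images of cubes under a quasisymmetric map of $\R^n$, and the translates and dilates of any bounded Borel set with an interior point. Unlike quasicubes, shapes need not tile space or nest, and nothing is required of their boundaries.
\end{example}

Informally, our result is that under the $A_2^\alpha$ condition, \eqref{norm} holds if and only if
\[
\int_E|T^\alpha(\mathbf 1_E\sigma)|^2d\omega\lesssim|E|_\sigma,\qquad
\int_E|T^{\alpha,*}(\mathbf 1_E\omega)|^2d\sigma\lesssim|E|_\omega,\qquad E\in\mathcal E .
\]
One may test instead on the translates and dilates of a single function, such as a Gaussian, the Poisson kernel, a Haar wavelet, or the indicator of a bounded set of positive Lebesgue measure. We deduce both statements from a still weaker cancellation condition, and we find the sharp exponent in its normalization.

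For the Hilbert transform, the characterization by testing on intervals is due to Lacey, Sawyer, Shen and Uriarte-Tuero \cite{LaSaShUr} and Lacey \cite{Lac}, and to Hyt\"onen \cite{Hyt} when there are common point masses. In higher dimensions side conditions were used in \cite{SaShUr} and \cite{LaWi}, and the energy conditions turned out not to be necessary \cite{Saw1}. Very recently Li, Shen, Volberg and Wick \cite{LiShVoWi} proved that testing on cubes characterizes \eqref{norm} for the vector of Riesz transforms and arbitrary measures. They also discuss fractional Riesz transforms, and an $L^p$ version is in \cite{LiSaShWi}. Their proof uses the component of the Riesz kernel normal to a graph in order to bound a positive operator.

For \emph{doubling} measures, Alexis, Sawyer and Uriarte-Tuero \cite[Section 7]{AlSaUr} showed how to pass from cubes to balls, and to translates and dilates of a fixed set. Sawyer \cite{Saw2} treated cancellation conditions of the kind in \cite[Chapter VII]{Ste}, again under doubling hypotheses. Without doubling, a cube can carry all of its mass next to its boundary, and the interaction of adjacent cubes is not controlled by Muckenhoupt conditions \cite{GrPa}. So we do not try to recover the cube testing conditions, but prove \eqref{norm} directly. The proof has four ingredients:
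\begin{enumerate}
\item a covering argument that localizes the cancellation condition;
\item a reduction of NTV type in which testing is used only well inside cubes;
\item a corona argument for forms whose decay has order greater than $n-\alpha$;
\item a recursion that disposes of the Taylor terms of lower order, which are the terms that energy conditions were designed to control.
\end{enumerate}

\begin{remark}
Random grids, good cubes and surgery are due to Nazarov, Treil and Volberg \cite{NTV}. Weighted polynomial projections were introduced in this subject by Rahm, Sawyer and Wick \cite{RaSaWi}. Several of our ideas have counterparts in \cite{LiShVoWi}: higher order cancellation in place of energy, the selection of cubes by comparing their mass with that of their ancestors (Lemma \ref{corona}), the use of the embedding theorem of Culiuc and Treil \cite{CuTr} (Lemma \ref{embedding}), and the removal of polynomial tests by an induction. The induction in \cite{LiShVoWi} is on the dimension of semialgebraic sets. Ours is on leading monomials, as in the division algorithm for Gr\"obner bases, and it uses only the size and smoothness of the kernel.
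\end{remark}

\section{Statements of results}

Throughout we write $d=n-\alpha$. The measures $\sigma,\omega$ are locally finite positive Borel measures, possibly with common point masses. Balls are open, and cubes are half open with sides parallel to the axes.

\subsection{Fractional singular integrals of order $s$}

Let $s=\kappa+\delta$, where $\kappa\ge0$ is an integer and $0<\delta\le1$. A real kernel $K$ has \emph{order $s$} if both $K(x,y)$ and $K(y,x)$ satisfy
\begin{align*}
|\nabla_x^jK(x,y)|&\le C_{CZ}|x-y|^{-d-j},&&0\le j\le\kappa,\\
|\nabla_x^\kappa K(x,y)-\nabla_x^\kappa K(x',y)|&\le C_{CZ}|x-x'|^\delta|x-y|^{-d-s},&&|x-x'|\le\tfrac12|x-y|.
\end{align*}
Complex and vector kernels are treated one component at a time. If $x$ and $x'$ are both at distance at least $\rho$ from $y$, these conditions give
\begin{equation}\label{holder}
|\nabla_x^jK(x,y)-\nabla_x^jK(x',y)|\lesssim|x-x'|^\delta\rho^{-d-j-\delta},\qquad0\le j\le\kappa .
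\end{equation}

Fix a smooth nondecreasing $\chi$ that equals $0$ on $[0,1]$ and $1$ on $[2,\infty)$. The truncated kernels $K(x,y)\chi(|x-y|/a)\chi(b/|x-y|)$, $0<a<b$, have order $s$ uniformly. We write $T_\sigma f=T^\alpha(f\sigma)$ for the corresponding operators. The norm $\fN$ and all testing constants are suprema over the truncations.

\subsection{The $A_2^\alpha$ condition}

Set
\[
A_2^\alpha\equiv\sup_Q\frac{(\sigma\times\omega)\{(y,x)\in Q\times Q:x\ne y\}}{\ell(Q)^{2d}} .
\]
When there are no common point masses, this is the classical constant $\sup_Q|Q|_\sigma|Q|_\omega\ell(Q)^{-2d}$. It is then dominated by either of the one-tailed constants of \cite{SaShUr}.

\subsection{Testing conditions}

Put
\[
T^{<r}\sigma(x)\equiv\int_{|x-y|<r}K(x,y)\,d\sigma(y),\qquad\sigma^*(B)\equiv\sup_{t\ge1}t^{-2d}|tB|_\sigma ,
\]
with $K$ truncated. The \emph{cancellation constant} $\fW$ is the least constant such that
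\begin{equation}\label{weak}
\int_B|T^{<r}\sigma|^2d\omega\le\fW^2\sigma^*(B)\qquad\text{for all balls $B$, where $r$ is the radius of $B$.}
\end{equation}
For a family of shapes $\mathcal E$, and for a Borel function $\varphi$ with $\varphi_{z,t}(y)=\varphi((y-z)/t)$, let $\fT_{\mathcal E}$ and $\fT_\varphi$ be the least constants in
\begin{align*}
\|\mathbf 1_ET_\sigma\mathbf 1_E\|_{L^2(\omega)}&\le\fT_{\mathcal E}|E|_\sigma^{1/2},&&E\in\mathcal E,\\
\|T_\sigma\varphi_{z,t}\|_{L^2(\omega)}&\le\fT_\varphi\|\varphi_{z,t}\|_{L^2(\sigma)},&&z\in\R^n,\ t>0,\ \varphi_{z,t}\in L^2(\sigma).
\end{align*}
The dual constants $\fW^*,\fT_{\mathcal E}^*,\fT_\varphi^*$ are defined by interchanging $\sigma$ and $\omega$ and transposing the kernel.

\subsection{Statement of the theorems}

\begin{theorem}\label{main}
Let $0\le\alpha<n$, and let $\sigma,\omega$ be locally finite positive Borel measures on $\R^n$.
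\begin{enumerate}
\item If the kernel of $T^\alpha$ has order $s>n-\alpha$, then
\[
\fN\lesssim\sqrt{A_2^\alpha}+\fW+\fW^*\lesssim\sqrt{A_2^\alpha}+\fN ,
\]
with constants depending only on $n,\alpha,s,C_{CZ}$ and $\chi$. The same holds if \eqref{weak} is required only for the balls with $\sigma^*(B)\le9^d|B|_\sigma$, and likewise for its dual.
\item Conversely, suppose the kernel is $\mathbf K(x-y)$, where the vector $\mathbf K$ is smooth, homogeneous of degree $\alpha-n$ and nowhere zero on $\R^n\setminus\{0\}$. Then $\sqrt{A_2^\alpha}\lesssim\fN$.
\item The first inequality in (1) fails for the vector of $\alpha$-fractional Riesz transforms if $2d$ is replaced by any smaller exponent in the definitions of $\sigma^*$ and $\omega^*$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{tests}
Let $\alpha,\sigma,\omega$ and $T^\alpha$ be as in part (1) of Theorem \ref{main}.
\begin{enumerate}
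\item For every family of shapes $\mathcal E$,
\[
\fT_{\mathcal E}+\fT_{\mathcal E}^*\lesssim\fN\lesssim_\lambda\sqrt{A_2^\alpha}+\fT_{\mathcal E}+\fT_{\mathcal E}^* .
\]
\item Let $\varphi$ be a Borel function, not zero Lebesgue almost everywhere, with $|\varphi(y)|\lesssim(1+|y|)^{-\theta}$ for some $\theta>n-\alpha$. Then
\[
\fT_\varphi+\fT_\varphi^*\lesssim\fN\lesssim_\varphi\sqrt{A_2^\alpha}+\fT_\varphi+\fT_\varphi^* .
\]
\item For the Riesz kernel $(x-y)|x-y|^{\alpha-n-1}$ with $0\le\alpha\le n-1$, and every family of shapes, $\fN\approx_\lambda\fT_{\mathcal E}+\fT_{\mathcal E}^*$.
\end{enumerate}
\end{theorem}

\begin{remark}
With $\mathcal E$ the quasicubes, Theorem \ref{tests}(1) is the sufficiency part of \cite[Theorem 1]{SaShUr} without energy conditions, tails, weak boundedness or any restriction on point masses. With $\mathcal E$ the cubes and $\alpha=0$, Theorem \ref{tests}(3) is the testing characterization of \cite[Theorem 1.1]{LiShVoWi}. The last sentence of Theorem \ref{main}(1) says that only balls with a doubling property need be tested. For positive operators, such restricted testing goes back to \cite{HyLiSa}.
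\end{remark}

The hypothesis $s>n-\alpha$ holds for all the classical kernels. For the kernels of order $1+\delta$ allowed in \cite{SaShUr}, it requires $\alpha>n-1-\delta$. Our argument does not reach the remaining range.

\begin{problem}
If $s\le n-\alpha$ and the energy conditions are assumed, can quasicubes be replaced by balls in the theorem of \cite{SaShUr}?
\end{problem}

\section{Proof of Theorem \ref{main}}\label{setup}

The proof occupies the rest of the paper. Part (2) is proved in Section \ref{necessity}. Section \ref{comparison} contains part (3) and the deduction of Theorem \ref{tests}. Section \ref{ntv} reduces part (1) to Proposition \ref{form} below, which is proved in Sections \ref{twolemmas}--\ref{recursion}. Here we fix notation.

\subsection{Two consequences of the $A_2^\alpha$ condition}

Partition $\R^n$ into cubes $Q$ of side length $t$, and take Hilbert--Schmidt norms on the sets $Q\times3Q$. This gives
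\begin{equation}\label{avg}
\|\mathsf A_tf\|_{L^2(\omega)}\lesssim\sqrt{A_2^\alpha}\,\|f\|_{L^2(\sigma)},\qquad\mathsf A_tf(x)\equiv t^{-d}\int_{0<|x-y|\le t}|f|\,d\sigma .
\end{equation}
In particular every truncation has finite norm when $A_2^\alpha<\infty$.

For bounded $E$ let $\pu E\equiv\min_z|E\setminus\{z\}|_\omega$ be the punctured mass. If the sets $E_i\subset E$ are disjoint, then $\sum_i\pu{E_i}\le\pu E$. Moreover
\begin{equation}\label{punct}
|Q|_\sigma\pu Q\le A_2^\alpha\ell(Q)^{2d},\qquad\inf_{c\in\R}\int_Q|\phi-c|^2d\omega\le(\osc_Q\phi)^2\pu Q .
\end{equation}
For the first inequality, integrate $\pu Q\le|Q\setminus\{y\}|_\omega$ in $d\sigma(y)$. For the second, let $c$ be the value of $\phi$ at a point of $Q$ with the largest $\omega$-mass.

\subsection{Good grids}

Fix
\[
\eta=\tfrac12\min\{\delta,s-d\},\qquad\gamma=\frac{\eta}{d+s},\qquad\beta=s-\eta>\max\{d,\kappa\}.
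\]
Given $R>0$, let $Q_0$ and $Q_0'$ be translates of $[-4R,4R)^n$ by independent vectors, uniformly distributed in $[-2R,2R)^n$. Let $\cD=\bigcup_{i\ge0}\cD_i$ and $\cD'=\bigcup_{i\ge0}\cD_i'$ be their dyadic subcubes, where generation $i$ has side length $\ell_i=2^{3-i}R$. Let $Z_i$ be the union of the boundaries of the cubes in the periodic extension of $\cD_i$. A given point lies within $\varepsilon\ell_i$ of $Z_i$ with probability $O(\varepsilon)$.

A cube $J\in\cD_j'$ is \emph{good} if
\[
\dist(J,Z_i)>\ell_j^\gamma\ell_i^{1-\gamma}\qquad\text{for }0\le i\le j-\mathbf r .
\]
Goodness in $\cD$ is defined symmetrically. Given its own grid, a cube is bad with probability $O(2^{-\gamma\mathbf r})$. The integer $\mathbf r$ will be fixed large, depending only on $n$ and $\gamma$.

We write $\pi K$ for the parent of $K$, and $\ch^m(K)$ for the cubes $m$ generations below $K$. Let $\E_Qf$ be the $\sigma$-average of $f$ on $Q\in\cD$, and put
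\[
\hf(Q)\equiv\E_Qf-\E_{\pi Q}f .
\]
By convention $\E_{\pi Q_0}f=0$, and $\E_Qf=\E_{\pi Q}f$ if $|Q|_\sigma=0$. Then
\begin{equation}\label{bessel}
\sum_Q\hf(Q)^2|Q|_\sigma\le\|f\|^2 .
\end{equation}
Unlabelled norms are those of $L^2(\sigma)$ or $L^2(\omega)$, as appropriate. The weighted Haar projections are denoted $\triangle_I^\sigma$ for $I\in\cD$ and $\triangle_J^\omega$ for $J\in\cD'$.

For $I\in\cD_i$, let $\mathcal J(I)$ consist of the good cubes $J\in\cD'_{i+\mathbf r}$ contained in $I$. If $J\in\mathcal J(I)$ and $I\in\ch^m(K)$, then goodness and the choice of $\gamma$ give
\begin{equation}\label{good}
\dist(J,K^c)\ge2^{-\gamma(m+\mathbf r)}\ell(K),\qquad\frac{\ell(J)^\delta}{\dist(J,K^c)^{d+\delta}}\le\frac{2^{-\delta m/2}}{\ell(K)^d}.
\end{equation}

\subsection{The main form}

In the definitions below we retain only finitely many generations of $\cD$. No estimate will depend on how many. Put
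\[
\sQ_I\equiv\sum_{J\in\mathcal J(I)}\triangle_J^\omega,\qquad\sP_K\equiv\sum_{I\subset K}\sQ_I,\qquad U_K\equiv\sP_KT_\sigma\mathbf 1_K .
\]
The $\sQ_I$ are mutually orthogonal projections on $L^2(\omega)$.

\begin{proposition}\label{form}
If $s>d$ and $\sqrt{A_2^\alpha}+\fW\le1$, then for every truncation and every pair of grids,
\[
\Big\|\sum_{Q\in\cD}\hf(Q)U_Q\Big\|_{L^2(\omega)}\lesssim\|f\|_{L^2(\sigma)} .
\]
\end{proposition}

\section{Necessity of the $A_2^\alpha$ condition}\label{necessity}

\begin{proof}[Proof of Theorem \ref{main}(2)]
Let $\mathbf m$ be $\mathbf K/|\mathbf K|^2$ times a smooth cutoff equal to $1$ on $B(0,\sqrt n)$. Near the origin $\mathbf m$ is homogeneous of degree $d>0$. So its dyadic pieces have Fourier transforms with $L^1$ norms $O(2^{-jd})$, and $\widehat{\mathbf m}\in L^1$. For distinct points $x,y$ of a cube $Q$ with side length $\ell$,
\[
\ell^d\,\mathbf m\big((x-y)/\ell\big)\cdot\mathbf K(x-y)=1 .
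\]
Write $\mathbf m$ as an integral of exponentials, apply \eqref{norm}, and remove the truncation by monotone convergence. For Borel sets $E,F\subset Q$ we obtain
\[
(\sigma\times\omega)\{(y,x)\in E\times F:x\ne y\}\lesssim\ell^d\fN\sqrt{|E|_\sigma|F|_\omega}.
\]
Now start with $E=F=Q$, and delete each common atom from exactly one of the two sets, by independent fair coin tosses. The left side becomes $|E|_\sigma|F|_\omega$, which is therefore $O(\ell^{2d}\fN^2)$. Every pair of distinct points of $Q$ lies in $E\times F$ with probability at least $\frac14$. Taking expectations gives $A_2^\alpha\lesssim\fN^2$.
\end{proof}

The next computation is the one in \cite[Lemma 2.1]{LiShVoWi}, which makes no use of the shape of the set.

\begin{lemma}\label{riesz}
For the Riesz kernel with $d\ge1$, we have $\sqrt{A_2^\alpha}\lesssim_\lambda\fT_{\mathcal E}+\fT_{\mathcal E}^*$.
\end{lemma}

\begin{proof}
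Let $E\in\mathcal E$ have diameter $\ell$. Let $M$ be the $\sigma\times\omega$ measure of $E\times E$ minus the diagonal, and assume $M>0$. If $c$ is the $\sigma$-barycenter of $E$, then
\[
|E|_\sigma\int_E|x-c|^2d\omega+|E|_\omega\int_E|y-c|^2d\sigma=\iint_{E\times E}|x-y|^2d\sigma d\omega\le\ell^2M .
\]
Pair the truncated kernel with $x-y=(x-c)-(y-c)$ on $E\times E$, and use one testing condition for each term. In the limit,
\[
\ell^{1-d}M\le\iint_{E\times E,\ x\ne y}|x-y|^{1-d}d\sigma d\omega\lesssim(\fT_{\mathcal E}+\fT_{\mathcal E}^*)\,\ell\sqrt M .
\]
Finally, every cube lies in a shape of comparable diameter.
\end{proof}

\section{Comparison of the testing conditions}\label{comparison}

\subsection{Localizing the cancellation condition}

\begin{lemma}\label{local}
For every ball $B$ of radius $r$,
\[
\int_B|T^{<r}\sigma|^2d\omega+\int_B|T_\sigma\mathbf 1_{2B}|^2d\omega\lesssim(\fW^2+A_2^\alpha)|4B|_\sigma .
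\]
Here \eqref{weak} is needed only for balls $B'$ with $\sigma^*(B')\le9^d|B'|_\sigma$.
\end{lemma}

\begin{proof}
By \eqref{avg} it suffices to estimate the first integral. We use the inequality behind Hedberg's trick \cite{Hed}. If a measure $\mu$ satisfies $|B(x,t)|_\mu\le\min\{M,\Theta t^{2d}\}$ for all $t>t_0\ge0$, then
\begin{equation}\label{hedberg}
\int_{|x-y|\ge t_0}\frac{d\mu(y)}{|x-y|^d}\le d\int_0^\infty\min\{M,\Theta t^{2d}\}\frac{dt}{t^{d+1}}\lesssim\sqrt{M\Theta}.
\end{equation}
If $z\in B$ is an atom of $\omega$, take $\mu=\mathbf 1_{2B\setminus\{z\}}\sigma$, $t_0=0$ and $\Theta=CA_2^\alpha/\omega(\{z\})$. This gives
\begin{equation}\label{atom}
\omega(\{z\})\,|T^{<r}\sigma(z)|^2\lesssim A_2^\alpha|2B|_\sigma .
\end{equation}
So we may remove the largest atom of $\omega$ from the domain of integration, and assume that the remaining mass $\pu B$ is positive.

Write $B=B(x_0,r)$ and now set $\Theta=4^d\sup_{t\ge2r}t^{-2d}|B(x_0,t)|_\sigma$. By \eqref{punct}, $\Theta\pu B\lesssim A_2^\alpha$. For $x\in B$ put
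\[
\rho(x)=\sup\{t>0:|B(x,t)|_\sigma>\Theta t^{2d}\},\qquad\sup\emptyset=0 .
\]
Then $\rho(x)\le r$ and $|B(x,\rho(x))|_\sigma\ge\Theta\rho(x)^{2d}$. The Vitali covering lemma provides disjoint balls $B_i=B(x_i,\rho_i)$, with $\rho_i=\rho(x_i)>0$, such that each $x\in B$ with $\rho(x)>0$ lies in some $3B_i$ with $\rho(x)\le2\rho_i$. By the definition of $\rho_i$,
\[
\sigma^*(3B_i)\le\Theta(3\rho_i)^{2d}\le9^d|B_i|_\sigma .
\]
For such $x$ and $i$, both $r$ and $3\rho_i$ lie in $[\rho(x),3r]$. Hence \eqref{hedberg}, with $\mu=\mathbf 1_{4B}\sigma$ and $t_0=\rho(x)$, gives
\[
|T^{<r}\sigma(x)|^2\lesssim\Theta|4B|_\sigma+\sum_i\mathbf 1_{3B_i}(x)|T^{<3\rho_i}\sigma(x)|^2 .
\]
This also holds when $\rho(x)=0$. Integrating, we get the bound $A_2^\alpha|4B|_\sigma+\fW^2\sum_i|B_i|_\sigma$, and $\sum_i|B_i|_\sigma\le|2B|_\sigma$.
\end{proof}

The proof of the first inequality in Theorem \ref{main}(1) will use $\fW$ only through this lemma.

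\subsection{Shapes and single functions}

Let $B$ have radius $r$, and choose $E\in\mathcal E$ with $2B\subset E\subset2\lambda B$. On $B$ we have $|T_\sigma\mathbf 1_E-T^{<r}\sigma|\lesssim_\lambda\mathsf A_{3\lambda r}\mathbf 1_E$, and also $|E|_\sigma\le(2\lambda)^{2d}\sigma^*(B)$. By \eqref{avg},
\begin{equation}\label{fromshapes}
\fW\lesssim_\lambda\fT_{\mathcal E}+\sqrt{A_2^\alpha}.
\end{equation}
Since $\fT_{\mathcal E}\le\fN$, this proves the second inequality in Theorem \ref{main}(1).

\begin{proof}[Proof of Theorem \ref{tests}, assuming Theorem \ref{main}(1)]
Part (1) follows from \eqref{fromshapes} and its dual. Part (3) then follows from Lemma \ref{riesz}.

For part (2), choose $\psi\in C_c^\infty$ so that $\Phi=\varphi*\psi$ does not vanish at the origin. Then $\Phi$ is Lipschitz, $|\Phi(y)|\lesssim(1+|y|)^{-\theta}$, and $|\Phi|\gtrsim1$ on some ball $B(0,r_0)$. Given $B=B(z,r)$ with $\sigma^*(B)<\infty$, put $t=r/r_0$. For $w$ in the support of $\psi$,
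\[
\|\varphi_{z+tw,t}\|_{L^2(\sigma)}^2\lesssim\sum_{j\ge0}2^{-2\theta j}|2^jB|_\sigma\lesssim\sigma^*(B).
\]
Since $\Phi_{z,t}=\int\psi(w)\varphi_{z+tw,t}\,dw$, Minkowski's inequality gives $\|T_\sigma\Phi_{z,t}\|\lesssim\fT_\varphi\sigma^*(B)^{1/2}$. On $B$,
\[
|T_\sigma\Phi_{z,t}-\Phi_{z,t}\,T^{<r}\sigma|\lesssim\sum_{j\ge0}2^{-j}\mathsf A_{2^{-j}r}\mathbf 1_{2B}+\sum_{j\ge1}2^{-\theta j}\mathsf A_{2^jr}\mathbf 1_{2^{j+1}B}.
\]
By \eqref{avg} and $\theta>d$, the right side has norm $O(\sqrt{A_2^\alpha\sigma^*(B)})$. As $|\Phi_{z,t}|\gtrsim1$ on $B$, we conclude that $\fW\lesssim\fT_\varphi+\sqrt{A_2^\alpha}$. The dual estimate is proved in the same way.
\end{proof}

\subsection{Sharpness of the exponent}

\begin{proof}[Proof of Theorem \ref{main}(3)]
Replace $2d$ by $\theta<2d$. We may assume $\theta>0$. For a unit vector $e$ and $R\ge2$, let
\[
\sigma=\sum_{j=1}^L2^{-2dj}\delta_{2^{-j}e},\qquad\omega=\delta_0+R^{2d}\delta_{Re}.
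\]
Then $A_2^\alpha\lesssim1$. Applying the adjoint to $\mathbf 1_{\{0\}}$ shows that $\fN^2\gtrsim L$. Since $\omega$ consists of two atoms, \eqref{atom} gives $\fW\lesssim1$.

For the dual condition, let $B$ have radius $r$ and meet the support of $\sigma$. The left side vanishes if $r\le2^{-L}$, and is otherwise $O(L+R^{2d}\mathbf 1_{\{r>R/2\}})$. On the right side,
\[
\sup_{t\ge1}t^{-\theta}|tB|_\omega\gtrsim R^{2d}\min\{1,r/R\}^\theta .
\]
So $\fW^*\lesssim1$ as soon as $R^{2d-\theta}2^{-L\theta}\ge L$. Now let $L\to\infty$.
\end{proof}

\section{Preliminaries of NTV type}\label{ntv}

From now on the truncation is fixed, and $\fN<\infty$ denotes its norm. After multiplying $\sigma$ by a constant, we assume $\sqrt{A_2^\alpha}+\fW+\fW^*\le1$. Let $\E_i$ be conditional expectation on $\cD_i$ with respect to $\sigma$. Put $D_0=\E_0$ and $D_i=\E_i-\E_{i-1}$, and define $D_j'$ likewise from $\omega$ and $\cD'$. Let $Z_i(\varepsilon)$ be the closed $4\varepsilon\ell_i$-neighbourhood of $Z_i$.

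\begin{lemma}\label{comparable}
For $0<\varepsilon<1$ and $h=D_if$, we have $\|\mathbf 1_{Q_0'\setminus Z_i(\varepsilon)}T_\sigma h\|\le C_\varepsilon\|h\|$.
\end{lemma}

\begin{proof}
If $x\in Q_0'\setminus Z_i(\varepsilon)$, the step function $h$ is constant on $B(x,\varepsilon\ell_i)$, and
\[
|T_\sigma h(x)|\le|h(x)|\,|T^{<\varepsilon\ell_i}\sigma(x)|+C_\varepsilon\sum_{m\ge0}2^{-\delta m}\mathsf A_{2^m\ell_i}h(x).
\]
For $i=0$ this uses only the size of the kernel. For $i\ge1$, we subtract $K(x,c_I)$ from $K(x,y)$ on each $I\in\cD_{i-1}$ with $\dist(x,I)\ge\ell_i$. Here $c_I$ is the center of $I$, and $h$ has mean zero on $I$. The series is bounded by \eqref{avg}.

For the first term, let $I\in\cD_i$ and cover $I\setminus Z_i(\varepsilon)$ by $C_\varepsilon$ balls $B$ of radius $\varepsilon\ell_i$ centered in that set. Then $4B\subset I$, and Lemma \ref{local} applies.
\end{proof}

\begin{lemma}\label{carleson}
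For $Q\in\cD$ we have $\|U_Q\|^2\lesssim|Q|_\sigma$.
\end{lemma}

\begin{proof}
Take a Whitney family of balls $B_a$ with radii comparable to their distances to $Q^c$. We choose it so that the balls $\frac12B_a$ cover the interior of $Q$, while the balls $4B_a$ lie in $Q$ and have bounded overlap. Let $J$ range over the maximal cubes of $\bigcup_{I\subset Q}\mathcal J(I)$. These are disjoint, and $\dist(J,Q^c)\ge2^{(1-\gamma)\mathbf r}\ell(J)$. So for large $\mathbf r$, each $J$ lies in a ball $B_a$ of radius comparable to $\dist(J,Q^c)$. By \eqref{holder} and \eqref{good},
\[
\osc_JT_\sigma\mathbf 1_{Q\setminus2B_a}\lesssim|Q|_\sigma\ell(Q)^{-d}.
\]
Hence Lemma \ref{local} and \eqref{punct} give
\begin{align*}
\|U_Q\|^2&\le\sum_J\inf_c\int_J|T_\sigma\mathbf 1_Q-c|^2d\omega\\
&\lesssim\sum_a\int_{B_a}|T_\sigma\mathbf 1_{2B_a}|^2d\omega+\frac{|Q|_\sigma^2\pu Q}{\ell(Q)^{2d}}\lesssim|Q|_\sigma .\qedhere
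\end{align*}
\end{proof}

\begin{lemma}\label{disjoint}
We have $\big\|\sum_i\sum_{I\in\cD_i}\sQ_IT_\sigma\E_if-\sum_Q\hf(Q)U_Q\big\|\lesssim\|f\|$.
\end{lemma}

\begin{proof}
Write $\E_if=\sum_{\ell(Q)\ge\ell_i}\hf(Q)\mathbf 1_Q$. The terms with $Q\supset I$ produce $\sum_Q\hf(Q)U_Q$. Every other $Q$ lies in $\pi K\setminus K$ for a unique $K\supset I$. So the difference equals
\[
\sum_{0\le t\le m}\ \sum_{K\ne Q_0}\ \sum_{I\in\ch^m(K)}\sQ_IT_\sigma h_{K,t},\qquad h_{K,t}=\sum_{\substack{Q\subset\pi K\setminus K\\ \ell(Q)=2^{-t}\ell(K)}}\hf(Q)\mathbf 1_Q .
\]
By \eqref{holder}, \eqref{good} and \eqref{punct},
\[
\sum_{I\in\ch^m(K)}\|\sQ_IT_\sigma h_{K,t}\|^2\lesssim2^{-\delta m}\frac{|\pi K|_\sigma\pu K}{\ell(K)^{2d}}\|h_{K,t}\|^2\lesssim2^{-\delta m}\|h_{K,t}\|^2 .
\]
For fixed $t$ and $m$ the terms are orthogonal, and $\sum_K\|h_{K,t}\|^2\le2^n\|f\|^2$. It remains to sum $(m+1)2^{-\delta m/2}$.
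\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(1), assuming Proposition \ref{form}]
Choose $f,g$ of norm one, supported in some ball $B(0,R)$, with $\langle T_\sigma f,g\rangle_\omega\ge\frac34\fN$. Form the grids of Section \ref{setup}. Let $f_{\rm bad}=\sum_{I\text{ bad}}\triangle_I^\sigma f$ and $f_{\rm good}=f-f_{\rm bad}$, and likewise for $g$. For large $\mathbf r$, the expectation of $\|f_{\rm bad}\|+\|g_{\rm bad}\|$ is at most $\frac14$. Thus $\frac12\fN$ is at most the expectation of
\[
\langle T_\sigma f_{\rm good},g_{\rm good}\rangle_\omega=\lim_{M\to\infty}\sum_{i,j\le M}\langle T_\sigma D_if_{\rm good},D_j'g_{\rm good}\rangle_\omega .
\]

A good cube $J\in\cD'_{i+\mathbf r}$ with $\triangle_J^\omega g\ne0$ meets $Q_0$ and misses $Z_i$, so it lies in a cube of $\cD_i$. Hence the terms with $j>i+\mathbf r$ add up to
\[
\sum_{i<M-\mathbf r}\ \sum_{I\in\cD_i}\langle\sQ_IT_\sigma\E_if_{\rm good},g\rangle_\omega .
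\]
This is $O(1)$ by Lemma \ref{disjoint} and Proposition \ref{form}. The terms with $i>j+\mathbf r$ are symmetric.

Since $|D_j'g_{\rm good}|\le|D_j'g|$ pointwise, Lemma \ref{comparable} bounds the remaining terms by
\[
\sum_{|i-j|\le\mathbf r}\|D_if\|\big(C_\varepsilon\|D_j'g\|+\fN\|\mathbf 1_{Z_i(\varepsilon)}D_j'g\|\big).
\]
The function $D_j'g$ is independent of $\cD$. So the expectation of $\|\mathbf 1_{Z_i(\varepsilon)}D_j'g\|^2$ is $O(\varepsilon)$ times that of $\|D_j'g\|^2$. The Cauchy--Schwarz inequality now gives $\frac12\fN\le C_\varepsilon+C\sqrt\varepsilon\,\fN$. Taking $\varepsilon$ small, we get $\fN\lesssim1$.
\end{proof}

\section{A corona lemma and an embedding lemma}\label{twolemmas}

A \emph{subtree} with top $K_0$ is a set $\cK\subset\cD$ of subcubes of $K_0$ that contains $K_0$ and, with each of its cubes, all the ancestors of that cube inside $K_0$. We write $\cK'=\cK\setminus\{K_0\}$. For $K\ne Q_0$ set $a_K\equiv|\pi K|_\sigma\ell(K)^{-d}$. By \eqref{punct},
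\begin{equation}\label{aK}
a_K^2\pu{\pi K}\lesssim|\pi K|_\sigma .
\end{equation}

We will use the scalar Carleson embedding theorem in the following form. Suppose numbers $c_L\ge0$, indexed by a family of dyadic cubes, satisfy $\sum_{L\subset Q}c_L\le|Q|_\sigma$ for each $Q$ in the family. Then $\sum_Lc_L|\E_Lf|^2\le4\|f\|^2$.

\subsection{The Corona Lemma}

\begin{lemma}\label{corona}
Let $\cK$ be a subtree. Let $\sR_L$, $L\in\cK$, be orthogonal projections on a Hilbert space, with $\sR_L\le\sR_K$ for $L\subset K$ and $\sR_L\sR_K=0$ for disjoint $L,K$. Suppose the vectors $v_Q=\sR_Qv_Q$ and $w_K\equiv\sR_Kv_{\pi K}-v_K$ satisfy
\[
\|v_Q\|^2\lesssim|Q|_\sigma,\qquad\|\sR_Lw_K\|\lesssim2^{-\beta m}a_K\sqrt{\pu K},
\]
for $Q\in\cK$, $K\in\cK'$ and $L\in\cK\cap\ch^m(K)$, $m\ge0$. Then $\|\sum_{Q\in\cK'}\hf(Q)v_Q\|\lesssim\|f\|$.
\end{lemma}

\begin{proof}
All cubes in this proof belong to $\cK$, and we may assume $\E_{K_0}f=0$. Fix $\beta'$ with $d<\beta'<\beta$. Call $G$ a \emph{stopping cube} if
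\[
|G|_\sigma\ell(G)^{-2\beta'}\ge|L|_\sigma\ell(L)^{-2\beta'}\qquad\text{for all }L\supset G .
\]
The corona $\mathcal C_G$ consists of the cubes for which $G$ is the smallest stopping cube containing them. Thus
\begin{equation}\label{light}
|P|_\sigma\le2^{-2\beta'm}|G|_\sigma,\qquad P\in\mathcal C_G\cap\ch^m(G).
\end{equation}
The projections $\mathsf D_L=\sR_L-\sum_{\pi L'=L}\sR_{L'}$ are mutually orthogonal, and $\sR_Q=\sum_{L\subset Q}\mathsf D_L$. Put $\mathsf C_G=\sum_{L\in\mathcal C_G}\mathsf D_L$. We must bound the $\ell^2$ norm in $G$ of
\[
\mathsf C_G\sum_{Q\in\cK'}\hf(Q)v_Q=\sum_{G\subset Q\subsetneq K_0}\hf(Q)\mathsf C_Gv_Q+\sum_{Q\in\mathcal C_G\setminus\{G\}}\hf(Q)\mathsf C_Gv_Q\equiv I_G+II_G .
\]

\emph{The terms $I_G$.} If $K=\pi^mG\in\cK'$, then \eqref{aK} and the stopping condition give
\[
\|\sR_Gw_K\|\lesssim2^{-\beta m}|\pi K|_\sigma^{1/2}\lesssim2^{-(\beta-\beta')m}|G|_\sigma^{1/2}.
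\]
Summing over $m\ge j$, we get $\|\sR_G(v_{K_0}-v_{\pi^jG})\|\lesssim2^{-(\beta-\beta')j}|G|_\sigma^{1/2}$. Therefore
\[
\|I_G\|\lesssim|\E_Gf|\,\|\mathsf C_Gv_{K_0}\|+\sum_{j\ge0}2^{-(\beta-\beta')j}|\hf(\pi^jG)|\,|G|_\sigma^{1/2}.
\]
The case $j=0$ of the previous estimate shows that $\sum_{G'\subset G}\|\mathsf C_{G'}v_{K_0}\|^2=\|\sR_Gv_{K_0}\|^2\lesssim|G|_\sigma$. So Carleson embedding controls the first term. For the second, \eqref{bessel} gives $\sum_G\hf(\pi^jG)^2|G|_\sigma\le\|f\|^2$ for each $j$.

\emph{The terms $II_G$.} Let $f_G=\sum_{P\in\mathcal C_G}\triangle_P^\sigma f$. Then $\sum_G\|f_G\|^2\le\|f\|^2$, and the number $x_L\equiv\E_Lf-\E_Gf$ equals $\E_Lf_G$ for $L\in\mathcal C_G$. Summation by parts gives
\[
II_G=\sum_{L\in\mathcal C_G}x_L\mathsf D_Lv_L+\mathsf C_G\sum_{K\in\mathcal C_G\setminus\{G\}}x_{\pi K}w_K .
\]
If $\pi K\in\mathcal C_G\cap\ch^m(G)$, then by \eqref{light} and \eqref{punct},
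\begin{equation}\label{smallw}
\|w_K\|^2\lesssim|\pi K|_\sigma^2\pu G\,\ell(K)^{-2d}\lesssim2^{-2(\beta'-d)m}|\pi K|_\sigma .
\end{equation}
The $w_K$ of one generation are orthogonal, so the second sum has norm $O(\|f_G\|)$. For $Q\in\mathcal C_G$ we also have
\[
\sum_{L\in\mathcal C_G,\ L\subset Q}\mathsf D_Lv_L=\mathsf C_G\Big(v_Q-\sum_{K\in\mathcal C_G,\ K\subsetneq Q}w_K\Big).
\]
By \eqref{smallw} this has norm $O(|Q|_\sigma^{1/2})$. Thus the numbers $\|\mathsf D_Lv_L\|^2$ satisfy the Carleson condition on $\mathcal C_G$, and the first sum also has norm $O(\|f_G\|)$.
\end{proof}

\subsection{The Embedding Lemma}

The following is a form of the theorem of Culiuc and Treil \cite{CuTr}. The interpolation step in its proof is theirs.

\begin{lemma}\label{embedding}
For $L$ in a subtree $\cK$, let $W_L$ be a subspace of the range of $\sP_L$, of dimension at most $D$. Let $\Pi_L$ be the orthogonal projection onto $W_L$, and suppose $\sP_LW_K\subset W_L$ for $L\subset K$. Let $\Psi_L$ be linear maps from $W_L$ to a Hilbert space such that
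\[
O_K(w)\equiv\sum_{L\in\cK,\ L\subset K}\|\Psi_L\sP_Lw\|^2\le\|w\|^2,\qquad K\in\cK,\ w\in W_K .
\]
Then $\sum_{L\in\cK}\|\Psi_L\Pi_Lg\|^2\le C_D\|g\|^2$.
\end{lemma}

\begin{proof}
Assume $D\ge1$, and identify $O_K$ with an operator on $W_K$ satisfying $0\le O_K\le I$. For $0<u\le1$, the vector $w_K^u=(I+uO_K)^{-1}\Pi_Kg$ minimizes $\|\sP_Kg-w\|^2+uO_K(w)$ over $w\in W_K$. Call the minimum $F_K$. Using $\sP_Lw_K^u$ as a competitor for each child $L\in\cK$ of $K$, we get
\[
\sum_{L\in\cK,\ \pi L=K}F_L\le F_K-u\|\Psi_Kw_K^u\|^2 .
\]
Hence $\sum_K\|\Psi_Kw_K^u\|^2\le F_{K_0}/u\le\|g\|^2/u$.

By Cramer's rule, $\det(I+uO_K)w_K^u$ is a polynomial in $u$ of degree less than $D$. Its value at $u=0$ is $\Pi_Kg$, and the determinant is at most $2^D$. Lagrange interpolation at $u=1/D,2/D,\dots,1$ finishes the proof.
\end{proof}

\section{Taylor expansion of the main form}\label{taylor}

The differences $\sP_K(U_{\pi K}-U_K)$ decay at best to first order, which is not enough for Lemma \ref{corona} when $d\ge1$. In this section we isolate the finitely many directions responsible.

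Let $\Gamma$ be the set of pairs $\xi=(\mu,\nu)$ of multi-indices in $\mathbb Z_+^n$ with $|\nu|\ge1$ and $|\xi|\equiv|\mu|+|\nu|\le\kappa$. Put $D=\#\Gamma$. Let $\cM$ be the span of the monomials $c^\mu t^\nu$, $(\mu,\nu)\in\Gamma$, in the variables $(c,t)\in\R^n\times\R^n$. When $\kappa=0$ we have $\cM=\{0\}$.

Each $L\in\cD$ gives a basis
\[
z_L^\xi=\ell(L)^{-|\xi|}(c-c_L)^\mu t^\nu,\qquad\xi\in\Gamma .
\]
For $b\in\cM$, let $H_j(b,L)$ be the vector of its coefficients of degree $|\xi|=j$ in this basis. Put $\|b\|_L=\sum_j|H_j(b,L)|$, using $\ell^1$ norms. For $L\in\ch^m(K)$ the binomial theorem gives
\begin{equation}\label{recenter}
2^{jm}H_j(b,L)=H_j(b,K)+O\Big(\sum_{i>j}|H_i(b,K)|\Big).
\end{equation}
This system is triangular and $1\le j\le\kappa$, so
\begin{equation}\label{scaling}
2^{-\kappa m}\|b\|_K\lesssim\|b\|_L\lesssim2^{-m}\|b\|_K .
\end{equation}

We realize $b\in\cM$ as a function in $L^2(\omega)$ by
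\[
[b]\equiv\sum_{I\in\cD}\sQ_I\big(b(c_I,\cdot-c_I)\big).
\]
If $h$ is a polynomial in $c$ alone and $hb\in\cM$, then
\begin{equation}\label{module}
\sQ_I[hb]=h(c_I)\,\sQ_I[b].
\end{equation}
This identity is the reason for doubling the variables. A polynomial $q$ on $\R^n$ of degree at most $\kappa$ gives an element $\widetilde q(c,t)=q(c+t)-q(c)$ of $\cM$, and $\sQ_I[\widetilde q]=\sQ_Iq$.

Let $\lambda_L$ be the largest value of $\ell(I)/\ell(L)$ over the cubes $I\subset L$ with $\mathcal J(I)\ne\emptyset$. If there is no such cube, then $\sP_L=0$ and we put $\lambda_L=0$. Every monomial in $\cM$ contains a factor of $t$. So \eqref{punct} gives $\|\sQ_I[b]\|\lesssim\frac{\ell(I)}{\ell(L)}\|b\|_L\sqrt{\pu I}$ for $I\subset L$. Summing over generations,
\begin{equation}\label{size}
\|\sP_L[b]\|\lesssim\lambda_L\|b\|_L\sqrt{\pu L}.
\end{equation}

\begin{lemma}\label{expansion}
For $K\ne Q_0$ there is a decomposition
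\[
\sP_K(U_{\pi K}-U_K)=\sum_{L\subset K}\big(\sP_L[b_{K,L}]+y_{K,L}\big),
\]
with $b_{K,L}\in\cM$ and $y_{K,L}$ in the range of $\sQ_L$. Both vanish if $\lambda_L=0$. Otherwise, for $L\in\ch^m(K)$,
\[
\|b_{K,L}\|_L\lesssim2^{-\beta m}\lambda_L^{-\eta}a_K,\qquad\|y_{K,L}\|\lesssim2^{-\beta m}a_K\sqrt{\pu L}.
\]
\end{lemma}

\begin{proof}
The left side is $\sP_K\phi$, where $\phi=T_\sigma\mathbf 1_{\pi K\setminus K}$. If $\lambda_L>0$, choose $I\subset L$ attaining $\lambda_L$, and let $x_L$ be the center of a cube in $\mathcal J(I)$. Let $q_L$ be the Taylor polynomial of $\phi$ of degree $\kappa$ at $x_L$. Put
\[
b_{K,K}=\widetilde q_K,\qquad b_{K,L}=\widetilde q_L-\widetilde q_{\pi L}\quad(L\subsetneq K),\qquad y_{K,L}=\sQ_L(\phi-q_L).
\]
The decomposition follows by applying each $\sQ_I$ and telescoping.

Fix $L\in\ch^m(K)$ with $\lambda_L>0$, and let $\rho=(2^{-m-\mathbf r}\lambda_L)^\gamma\ell(K)$. By \eqref{good}, the convex set $\{x:\dist(x,K^c)\ge\rho\}$ contains $x_L$ and all the cubes of $\mathcal J(L)$. It also contains $x_{\pi L}$ when $m\ge1$. By \eqref{holder}, the $\delta$-H\"older seminorm of $\nabla^\kappa\phi$ on this set is at most a constant times
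\[
|\pi K|_\sigma\rho^{-d-s}\lesssim a_K\ell(K)^{-s}(2^m/\lambda_L)^\eta=2^{-\beta m}\lambda_L^{-\eta}a_K\,\ell(L)^{-s}.
\]
Taylor's formula now gives the bound for $b_{K,L}$ when $m\ge1$. With \eqref{punct} it also gives the bound for $y_{K,L}$, since $\lambda_L=1$ whenever $\sQ_L\ne0$. For $b_{K,K}$, use $|\nabla^j\phi(x_K)|\lesssim|\pi K|_\sigma\rho^{-d-j}$ for $j\le\kappa$.
\end{proof}

\section{The recursion}\label{recursion}

For a subtree $\cK$ with top $K_0$, define
\[
\sU_\cK f\equiv\sum_{Q\in\cK'}\hf(Q)U_Q .
\]
This depends only on $\mathbf 1_{K_0}f$, and it lies in the range of $\sP_{K_0}$.

The plan is as follows. Lemmas \ref{corona} and \ref{embedding} reduce the bound for $\sU_\cK$ to testing its adjoint on the functions $[p]$ with $p\in\cM$. Once $[p]$ is about as large as \eqref{size} permits, its norm decays geometrically on smaller cubes, and the test is easy. Where $[p]$ is much smaller than that, we treat $p\approx0$ as an algebraic relation and use it to eliminate a monomial. The second alternative can be iterated at most $D$ times.

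\subsection{Relations}

Fix an additive map $\xi\mapsto\langle\xi\rangle$ from $\mathbb Z_+^{2n}$ to $\mathbb Z_+$ that is injective on $\Gamma$. For example, read $\xi$ as the digits of a number in base $\kappa+1$. Define $N_0=1$ and $N_k=DN_{k-1}+7D^3$.

The constant $C_*$ in the next definition is the one produced by Lemma \ref{newrelation}. The proof of that lemma uses no relations, so there is no circularity.

\begin{definition}\label{relation}
Let $\cK$ be a subtree, let $\xi\in\Gamma$, and let $\emptyset\ne\Lambda\subset\{1,\dots,N_D\}$. A \emph{$\Lambda$-relation on $\cK$ with leader $\xi$} is a family of polynomials
\[
p_L=z_L^\xi+\sum_{\zeta\in\Gamma\setminus\{\xi\},\ |\zeta|\le|\xi|}p_{L,\zeta}z_L^\zeta,\qquad L\in\cK,
\]
together with a function $\varepsilon\ge0$ on $\cK$, having the following properties.
\begin{enumerate}
\item[(R1)] $\|p_L\|_L\le C_*$, and for every $\tau\in\Lambda$,
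\[
\sum_{\zeta\ne\xi,\ |\zeta|=|\xi|}|p_{L,\zeta}|2^{\tau\langle\zeta\rangle}\le\tfrac12\,2^{\tau\langle\xi\rangle}.
\]
\item[(R2)] For $P\in\cK$ and $m\ge0$,
\[
\sum_{L\in\cK\cap\ch^m(P)}\|\sP_L[p_L]\|^2\le C_*4^{\kappa m}\varepsilon(P)^2\pu P .
\]
\item[(R3)] $\sqrt\varepsilon\le\sum_i\theta_i\mathbf 1_{\mathcal A_i}$ on $\cK$, where each $\mathcal A_i$ is a family of pairwise disjoint cubes, $\theta_i\ge0$ and $\sum_i\theta_i\le C_*$.
\end{enumerate}
The \emph{staircase} of a list of relations is the set $S\subset\Gamma$ obtained by deleting every $\xi+(\mu,0)$ with $\xi$ a leader and $\mu\in\mathbb Z_+^n$. We put $V_S=\operatorname{span}\{z_L^\zeta:\zeta\in S\}$.
\end{definition}

The set $S$ is closed under decreasing the first multi-index, so $V_S$ does not depend on $L$. A relation remains a relation when $\cK$ is replaced by a smaller subtree, or $\Lambda$ by a nonempty subset.

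\subsection{The Elimination Lemma}

\begin{lemma}\label{elimination}
Suppose $\cK$ carries a list of at most $D$ $\Lambda$-relations, with staircase $S$. Let $\mathfrak P$ be the least constant such that
\begin{equation}\label{polytest}
\Big|\sum_{Q\in\cK,\ Q\subsetneq K_1}\hf(Q)\langle U_Q,[p]\rangle_\omega\Big|\le\mathfrak P\,\|f\|\,\|\sP_{K_1}[p]\|
\end{equation}
for all $f$, all $K_1\in\cK$ and all $p\in V_S$. Then $\|\sU_\cK\|\lesssim1+\mathfrak P$.
\end{lemma}

\begin{proof}
Denote the relations by $(p^l_L,\varepsilon_l)$ and their leaders by $\xi_l$. Put $\varepsilon=\sum_l\varepsilon_l$ and $X_L=\sum_l\|\sP_L[p^l_L]\|$.

\emph{Step 1: division.} We claim that for $L\in\cK$ and $b\in\cM$ there is $b'\in V_S$ with
\begin{equation}\label{division}
\|b'\|_L\lesssim\|b\|_L,\qquad\|\sP_L[b-b']\|\lesssim\|b\|_LX_L .
\end{equation}
For each $\zeta\in\Gamma\setminus S$, choose a representation $\zeta=\xi_l+(\mu,0)$, and set
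\[
g_\zeta=\ell(L)^{-|\mu|}(c-c_L)^\mu\,p_L^l\in\cM .
\]
By \eqref{module}, $\|\sP_L[g_\zeta]\|\le X_L$. Consider the square matrix of the coefficients of $z_L^{\zeta'}$ in $g_\zeta$, for $\zeta,\zeta'\in\Gamma\setminus S$. Its entries are bounded, and it is block triangular with respect to degree. Fix $\tau\in\Lambda$. By (R1) and the additivity of $\langle\cdot\rangle$, each diagonal block is within $\frac12$ of the identity as an operator on $\ell^1$ with the weights $2^{\tau\langle\zeta\rangle}$. These weights are bounded above and below, so the matrix has a uniformly bounded inverse. Hence some $b'=b-\sum_\zeta x_\zeta g_\zeta$ with $|x_\zeta|\lesssim\|b\|_L$ lies in $V_S$. This proves \eqref{division}.

\emph{Step 2: the errors are absolutely summable.} Let $K\in\cK'$ and $L\subset K$. If $L\in\cK$, obtain $b'_{K,L}$ from $b_{K,L}$ by Step 1. Otherwise put $b'_{K,L}=b_{K,L}$. Define
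\[
e_K\equiv\sum_{L\in\cK,\ L\subset K}\sP_L[b_{K,L}-b'_{K,L}].
\]
For $L\in\ch^m(K)$, take the geometric mean of the bounds \eqref{size} and \eqref{division} with exponents $\eta$ and $1-\eta$. With Lemma \ref{expansion} this gives
\[
\|\sP_L[b_{K,L}-b'_{K,L}]\|\lesssim2^{-\beta m}a_K(\pu L)^{\eta/2}X_L^{1-\eta}.
\]
The terms of one generation are orthogonal. We sum their squares by H\"older's inequality and (R2) with $P=\pi K$. We then sum over $m$, using $\beta>\kappa$. Since $\varepsilon$ is bounded and $\eta\le\frac12$, \eqref{aK} yields
\[
\|e_K\|\lesssim a_K\,\varepsilon(\pi K)^{1-\eta}\sqrt{\pu{\pi K}}\lesssim\sqrt{\varepsilon(\pi K)\,|\pi K|_\sigma}.
\]
The vectors $e_K$ belonging to disjoint cubes are orthogonal. So (R3) implies that for any numbers $x_P$,
\begin{equation}\label{errors}
\Big\|\sum_{K\in\cK'}x_{\pi K}e_K\Big\|^2\lesssim\sup_{\mathcal A}\sum_{P\in\mathcal A}x_P^2|P|_\sigma ,
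\end{equation}
where $\mathcal A$ ranges over the pairwise disjoint subfamilies of $\cK$.

Now set
\[
U_Q'\equiv U_Q-\sum_{K\in\cK,\ K\subsetneq Q}e_K,\qquad Q\in\cK .
\]
Lemma \ref{carleson} and \eqref{errors} with $x_P=\mathbf 1_{\{P\subset Q\}}$ give $\|U_Q'\|^2\lesssim|Q|_\sigma$. Taking instead $x_P=(\E_Pf-\E_{K_1}f)\mathbf 1_{\{P\subset K_1\}}$, we obtain
\begin{equation}\label{replace}
\Big\|\sum_{Q\in\cK,\ Q\subsetneq K_1}\hf(Q)(U_Q-U_Q')\Big\|\lesssim\|f\|,\qquad K_1\in\cK .
\end{equation}
So it suffices to bound $\sum_{Q\in\cK'}\hf(Q)U_Q'$.

Let $\Pi_L$ be the orthogonal projection onto $W_L=\{\sP_L[p]:p\in V_S\}$, and let $\sR_L=\sP_L-\Pi_L$. For $L\subset K$ we have $\sP_LW_K=W_L$, and hence $\sR_L\le\sR_K$. We split $U_Q'=\sR_QU_Q'+\Pi_QU_Q'$.

\emph{Step 3: the components $\sR_QU_Q'$.} For $K\in\cK'$, Lemma \ref{expansion} gives
\[
\sP_K(U'_{\pi K}-U'_K)=\sP_K(U_{\pi K}-U_K)-e_K=\sum_{L'\subset K}\big(\sP_{L'}[b'_{K,L'}]+y_{K,L'}\big).
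\]
Let $L\in\cK\cap\ch^m(K)$. If $L\subset L'\subset K$, then $L'\in\cK$. So $b'_{K,L'}\in V_S$, and $\sR_L$ annihilates $\sP_{L'}[b'_{K,L'}]$. All the other terms that survive $\sR_L$ have $L'\subset L$. By \eqref{size}, \eqref{division} and Lemma \ref{expansion}, such a term with $L'\in\ch^{m'}(K)$ has norm $O(2^{-\beta m'}a_K\sqrt{\pu{L'}})$. Summing by generations,
\[
\|\sR_L(U'_{\pi K}-U'_K)\|\lesssim2^{-\beta m}a_K\sqrt{\pu L}.
\]
Thus Lemma \ref{corona} applies to $v_Q=\sR_QU_Q'$, and $\|\sum_{Q\in\cK'}\hf(Q)\sR_QU_Q'\|\lesssim\|f\|$.

\emph{Step 4: the components $\Pi_QU_Q'$.} For $g\in L^2(\omega)$ we have $\Pi_Qg=\Pi_Q\sR_{\pi Q}g+\sP_Q\Pi_{\pi Q}g$. Therefore
\[
\sum_{Q\in\cK'}\hf(Q)\langle\Pi_QU_Q',g\rangle_\omega=\sum_{Q\in\cK'}\hf(Q)\langle U_Q',\Pi_Q\sR_{\pi Q}g\rangle_\omega+\sum_{Q\in\cK'}\hf(Q)\langle U_Q',\Pi_{\pi Q}g\rangle_\omega .
\]
With $Q$ ranging over the children of $P$ in $\cK$,
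\[
\sum_Q\|\Pi_Q\sR_Pg\|^2\le\|\sR_Pg\|^2-\sum_Q\|\sR_Qg\|^2 .
\]
This telescopes in $P$. By \eqref{bessel}, the first sum is therefore $O(\|f\|\|g\|)$.

For $w\in W_P$, the functional $f\mapsto\sum_{Q\in\cK,\,\pi Q=P}\hf(Q)\langle U_Q',w\rangle_\omega$ depends only on $\triangle_P^\sigma f$. Write it as $\langle f,\Psi_Pw\rangle_\sigma$, with $\Psi_Pw$ in the range of $\triangle_P^\sigma$. These ranges are orthogonal. So the second sum is at most
\[
\|f\|\Big(\sum_{P\in\cK}\|\Psi_P\Pi_Pg\|^2\Big)^{1/2}.
\]
By the same orthogonality, \eqref{polytest} and \eqref{replace} say that
\[
\sum_{P\in\cK,\ P\subset K_1}\|\Psi_P\sP_Pw\|^2\lesssim(1+\mathfrak P)^2\|w\|^2,\qquad K_1\in\cK,\ w\in W_{K_1}.
\]
Lemma \ref{embedding} completes the proof.
\end{proof}

\subsection{Producing a new relation}

\begin{lemma}\label{newrelation}
Let $\cK$ be a subtree with top $K_1$, and let $0\ne p\in\cM$. Let $1\le k\le D$, and let $\Lambda\subset\{1,\dots,N_D\}$ satisfy $\#\Lambda\ge N_k$. Then $\cK$ can be partitioned into a set $\cK_{\rm low}$ and $\kappa$ families of subtrees, with the following properties.
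\begin{enumerate}
\item $\sum_{Q\in\cK_{\rm low}}\|\sP_Q[p]\|^2\lesssim\|\sP_{K_1}[p]\|^2$.
\item Within each family, the tops of the subtrees are pairwise disjoint.
\item Each of the subtrees $\cN$ carries a $\Lambda'$-relation, where $\Lambda'\subset\Lambda$ and $\#\Lambda'\ge N_{k-1}$. If $\xi$ is its leader and $K_2$ is the top of $\cN$, then the coefficient of $z_{K_2}^\xi$ in $p$ is nonzero.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1: stopping where $p$ is no longer small.} For $Q\in\cK$ define $\varepsilon_0(Q)$ by
\[
\|\sP_Q[p]\|=C\varepsilon_0(Q)\|p\|_Q\sqrt{\pu Q},
\]
with $\varepsilon_0(Q)=0$ if the left side vanishes. By \eqref{size} we can fix $C$ so that $\varepsilon_0\le1$. For $i\ge1$, let $\mathcal B_i$ be the family of maximal cubes of $\cK$ with $\varepsilon_0>2^{-i}$. Let $\cK_{\rm low}$ consist of the cubes of $\cK$ that lie at least $2i$ generations below a cube of $\mathcal B_i$, for some $i$. By \eqref{size} and \eqref{scaling},
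\begin{align*}
\sum_{Q\in\cK_{\rm low}}\|\sP_Q[p]\|^2&\lesssim\sum_{i\ge1}\sum_{P\in\mathcal B_i}4^{-2i}\|p\|_P^2\pu P\\
&\lesssim\sum_{i\ge1}4^{-i}\sum_{P\in\mathcal B_i}\|\sP_P[p]\|^2\lesssim\|\sP_{K_1}[p]\|^2 .
\end{align*}
This is (1).

The remaining cubes form a subtree $\mathcal L$ with top $K_1$. A cube of $\mathcal L$ with $2^{-i}<\varepsilon_0\le2^{1-i}$ belongs to one of the families $\bigcup_{P\in\mathcal B_i}\ch^m(P)$, $0\le m<2i$. Each of these families is pairwise disjoint, and $\sum_ii2^{-i/2}<\infty$. So $\varepsilon_0$ satisfies (R3) on $\mathcal L$.

\emph{Step 2: freezing the dominant degree.} Write $H_j(Q)=H_j(p,Q)$. Let $\vartheta>0$ be small, depending only on $n$ and $\kappa$. Let $j(Q)$ be the least $j\ge1$ such that
\[
\sum_{i>j}|H_i(Q)|\le\vartheta|H_j(Q)| .
\]
Then $j(Q)\le\deg p$ and $H_{j(Q)}(Q)\ne0$. Let $j_*(Q)$ be the minimum of $j(Q')$ over $Q\subset Q'\subset K_1$. This function does not increase when we pass to subcubes. So each set $\{Q\in\mathcal L:j_*(Q)=j\}$, $1\le j\le\kappa$, is a union of subtrees with disjoint tops. These are our families, and (2) holds.

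Fix one such subtree $\cN$, with top $K_2$. Then $j(K_2)=j$, and $j(L)\ge j$ for all $L\in\cN$. For $L\in\cN\cap\ch^m(K_2)$, \eqref{recenter} gives
\begin{equation}\label{frozen}
2^{jm}H_j(L)=H_j(K_2)+O(\vartheta|H_j(K_2)|),\qquad\sum_{i>j}|H_i(L)|\lesssim2^{-m}|H_j(L)| .
\end{equation}
For $i<j$ we have $|H_i(L)|\le\vartheta^{-1}\sum_{i'>i}|H_{i'}(L)|$. Downward induction on $i$ shows that $\|p\|_L\approx|H_j(L)|$.

\emph{Step 3: choosing the leader.} Let $h_\zeta$, $|\zeta|=j$, be the entries of $H_j(K_2)$. For two distinct indices with nonzero entries, the ratio
\[
|h_\zeta|2^{\tau\langle\zeta\rangle}\big/\big(|h_{\zeta'}|2^{\tau\langle\zeta'\rangle}\big)
\]
lies in $[1/(8D),8D]$ for at most $2\log_2(8D)+1\le7D$ integers $\tau$. Delete all such integers from $\Lambda$. There are at most $7D^3$ of them. For each remaining $\tau$, one weighted entry exceeds every other by a factor $8D$. By the pigeonhole principle and the definition of $N_k$, the same index $\xi$ does so for all $\tau$ in a set $\Lambda'$ with $\#\Lambda'\ge N_{k-1}$.

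All the weights $2^{\tau\langle\zeta\rangle}$ are bounded in terms of $n$ and $\kappa$. Hence $|h_\xi|\gtrsim|H_j(K_2)|$, with a constant independent of $\vartheta$. For $L\in\cN$, expand $p$ in the basis $z_L^\zeta$, discard the terms of degree greater than $j$, and divide by the coefficient of $z_L^\xi$. Call the result $p_L$. If $\vartheta$ is small enough, \eqref{frozen} shows that the divisor is comparable to $\|p\|_L$ in absolute value, and that (R1) holds.

By \eqref{frozen} and \eqref{size},
\[
\|\sP_L[p_L]\|\lesssim\frac{\|\sP_L[p]\|}{\|p\|_L}+\frac{\ell(L)}{\ell(K_2)}\sqrt{\pu L}.
\]
Square this and sum over $L\in\cN\cap\ch^m(P)$, using the lower bound in \eqref{scaling}. We obtain (R2) with
\[
\varepsilon(P)=\varepsilon_0(P)+\ell(P)/\ell(K_2).
\]
This function satisfies (R3), by Step 1 and because the cubes of one generation are disjoint. None of the constants depends on $p$, $\cK$ or $\Lambda$, and this fixes $C_*$.
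\end{proof}

\subsection{Completion of the proof}

\begin{proof}[Proof of Proposition \ref{form}]
We prove the following statement by induction on $k=0,1,\dots,D$.

\emph{Suppose $\cK$ carries a list of at most $D-k$ $\Lambda$-relations, where $\#\Lambda\ge N_k$, and the staircase $S$ has at most $k$ elements. Then $\|\sU_\cK\|\le C_k$.}

By Lemma \ref{elimination} it suffices to bound $\mathfrak P$. If $k=0$, then $V_S=\{0\}$ and $\mathfrak P=0$.

Let $k\ge1$, and fix $K_1\in\cK$ and $0\ne p\in V_S$. Apply Lemma \ref{newrelation} to the subtree $\{Q\in\cK:Q\subset K_1\}$. By Lemma \ref{carleson}, \eqref{bessel} and property (1), the cubes of $\cK_{\rm low}$ contribute to \eqref{polytest} at most a constant times
\[
\sum_{Q\in\cK_{\rm low}}|\hf(Q)|\,|Q|_\sigma^{1/2}\|\sP_Q[p]\|\lesssim\|f\|\,\|\sP_{K_1}[p]\| .
\]

Each subtree $\cN$, with top $K_2$, carries the old relations and one new one, all of which are $\Lambda'$-relations. The new leader belongs to $S$, because $p\in V_S$. So the new staircase has at most $k-1$ elements. The induction hypothesis and Lemma \ref{carleson} give
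\[
\Big\|\sum_{Q\in\cN\setminus\{K_1\}}\hf(Q)U_Q\Big\|\lesssim C_{k-1}\|\mathbf 1_{K_2}f\|+|\hf(K_2)|\,|K_2|_\sigma^{1/2}.
\]
Within each of the $\kappa$ families the tops are disjoint, so these vectors are orthogonal. They all lie in the range of $\sP_{K_1}$. Their total contribution to \eqref{polytest} is therefore $O((1+C_{k-1})\|f\|\|\sP_{K_1}[p]\|)$. Thus $\mathfrak P\lesssim1+C_{k-1}$, which closes the induction.

Finally take $k=D$, $\cK=\cD$, $\Lambda=\{1,\dots,N_D\}$ and the empty list of relations. This gives $\|\sU_\cD\|\lesssim1$. The single remaining term $\hf(Q_0)U_{Q_0}$ is bounded by Lemma \ref{carleson}. This proves Proposition \ref{form}, and with it Theorems \ref{main} and \ref{tests}.
\end{proof}

\end{document}
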